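\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{Lthm}{Theorem}
\renewcommand{\theLthm}{\Alph{Lthm}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\CC{{\mathbb C}}
\def\KK{{\mathbb K}}
\def\DD{{\mathbb D}}
\def\PP{{\mathbf P}}
\def\Oc{{\mathcal O}}
\def\Xc{{\mathcal X}}
\def\Yc{{\mathcal Y}}
\def\Zc{{\mathcal Z}}
\def\dra{\dashrightarrow}
\def\cl{\colon}
\def\eps{\varepsilon}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\sirr}{stab.irr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
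\DeclareMathOperator{\ord}{ord}

\title{The stable degree of irrationality of K3 surfaces is unbounded}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

Prompted by a conjecture of Bastianelli, De Poi, Ein, Lazarsfeld, and Ullery \cite{BDELU} on K3 surfaces of large genus, we ask whether such a surface can be brought close to rational by multiplying it with a projective space. We prove that it cannot, however large the projective space is.

The \textbf{degree of irrationality} $\irr(X)$ of a complex variety is the least degree of a dominant rational map $X\dra\PP^{\dim X}$. The \textbf{stable degree of irrationality} is
\[
\sirr(X):=\min_{k\ge0}\ \irr(X\times\PP^k)
\]
(see \cite{BDELU,Bas}).

\begin{Lthm}\label{A}
For every $d$ there is a $g_0$ with the following property. If $S$ is a complex projective K3 surface of Picard number one and genus $g\ge g_0$, then
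\[
\sirr(S)>d.
\]
More generally, let $X\to S$ be a fibration with rationally connected general fibers, of any dimension. If $X\dra Y$ is a dominant generically finite map of degree at most $d$ to a smooth projective variety, then $H^{2,0}(Y)\neq0$.
\end{Lthm}

The stable degree of irrationality was computed by Bastianelli \cite{Bas} for smooth surfaces of degree at least five in $\PP^3$, and by Yang \cite{Yang} for very general hypersurfaces of large degree. Their arguments use canonical forms to separate points, and a K3 surface has only one such form. For K3 surfaces, Stapleton \cite{Sta} proved $\irr(S)=O(\sqrt g)$, and Moretti \cite{Mor} constructed maps of small degree using vector bundles. The conjecture in \cite{BDELU} is that $\irr(S)$ is unbounded; see \cite{CM,BCCD,CLM} for a survey and recent discussions. In contrast, Chen \cite{Chen} showed that $\irr\le4$ for very general polarized abelian surfaces. The conjecture is contained in Theorem~\ref{A} as the case $k=0$, but our subject is the stable invariant, for which we know of no earlier lower bound that grows with $g$.

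The proof rests on two inequalities. We write $D\preceq D'$ if $D'-D$ is pseudoeffective, and we call a field extension \textbf{primitive} if it is nontrivial and has no proper intermediate field. The first inequality says that positivity of an adjoint divisor passes from one sheet of a primitive cover to all the others.

\begin{Lthm}\label{B}
Let $X\to Y\to\PP^m$, $m\ge2$, be surjective generically finite morphisms of smooth projective varieties, and let $H$ be the pullback of a hyperplane. Assume that $\CC(X)/\CC(Y)$ is primitive of degree $d$. Let $Z$ be a smooth projective model of the Galois closure on which the $d$ conjugate maps $x_1,\dots,x_d\cl Z\to X$ are morphisms. If $B$ is a semiample $\QQ$-divisor on $X$ and $K_X+(m+1)H-B$ is $\QQ$-linearly equivalent to an effective divisor, then
\[
x_j^*B\preceq C\cdot x_1^*\bigl(K_X+(m+2)H\bigr)\quad\text{for all }j,
\]
where $C$ depends only on $m$ and $d$.
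\end{Lthm}

The second inequality supplies the divisor $B$. From now on $S$ is a K3 surface with $\Pic(S)=\ZZ L$, $L$ is ample, and
\[
\lambda:=\sqrt{L^2}=\sqrt{2g-2}.
\]

\begin{Lthm}\label{C}
For every $m$ there is an $\eps>0$, independent of $S$, with the following property. Let $X$ be a smooth projective variety of dimension $m$, let $f\cl X\to S$ be a fibration with rationally connected general fibers, and let $H$ be a big and base point free divisor on $X$. Then
\[
\frac{\eps}{\lambda}\,f^*L\preceq K_X+(m+2)H.
\]
\end{Lthm}

These are combined as follows. Suppose the $2$-form of $S$ does not descend along a primitive cover $X\to Y$. Then its trace vanishes, and this forces the trace $M$ of $L$ to be divisible by $\lambda^2$. So $Y$ has a linear system $H$ of size $K_Y+M/\lambda^2$. Theorems~\ref{B} and~\ref{C} bound $M/\lambda$ by a multiple of $K_X+H$. For large $\lambda$ it follows that $X$ is of general type, which is absurd.

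Several of the ideas have precedents. The Hodge index theorem on the fiber square of a cover is the main tool in Kulikov's work on Chisini's conjecture \cite{Kul}. Congruences coming from the transcendental lattice appear in Dedieu's study of self-maps of K3 surfaces \cite{Ded}. When $X$ is a surface, Theorem~\ref{C} is a multiplicity estimate of the kind used by Ein and Lazarsfeld \cite{EL}. In higher dimensions it depends on a quantitative form of the splitting theorem of Cao and H\"oring \cite{CH}, whose strategy we follow, and on Birkar's boundedness theorems \cite{Bir1,Bir2}.

In \S\ref{sec:curves} we compare the dualizing sheaves of the stable models of a primitive cover of curves and of its Galois closure. In \S\ref{sec:adjoint} we apply this to lines in $\PP^m$ and prove Theorem~\ref{B}. In \S\ref{sec:fib} we show that a fibration over $S$ with a small relatively ample adjoint divisor is a product, and we deduce Theorem~\ref{C}. Theorem~\ref{A} is proved in \S\ref{sec:proof}. Appendix~\ref{app} shows that an almost positive bundle of degree zero on $S$ is trivial.

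The ground field is $\CC$. A \textbf{fibration} is a surjective morphism of normal projective varieties with connected fibers. Boundaries of pairs are effective $\QQ$-divisors, and $\delta$-lc means that all log discrepancies are at least $\delta>0$. We often omit pullbacks from the notation. Adjunction gives $\mu(\mu-1)\le\Gamma^2+2$ for a point of multiplicity $\mu$ on an integral curve $\Gamma\subset S$. Hence
\begin{equation}\tag{$*$}\label{mult}
\operatorname{mult}_pD\le 2a\lambda\quad\text{for every effective }D\sim_\QQ aL\text{ and every }p\in S.
\end{equation}

\section{Primitive Covers of Stable Curves}\label{sec:curves}

In this section we prove a version of Theorem~\ref{B} for families of curves, where the relevant divisors are nef.

Let $T$ be a projective variety of dimension $m-1\ge1$ with a nef and big divisor $A$. Let
\[
Z\to X\to Y\to\PP^1
\]
be finite maps of smooth projective geometrically irreducible curves over $\CC(T)$. Assume that $X\to Y$ is primitive of degree $d$, with Galois closure $Z$ and Galois group $G\subset\mathfrak S_d$. Let $x_1,\dots,x_d\cl Z\to X$ be the conjugate maps. Mark each curve at the preimage $\Sigma$ of $\{0,1,\infty\}$. Let $\Gamma\subset Z$ be the set of unmarked ramification points of $Z\to Y$.

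After replacing $T$ by a smooth alteration, all these points are rational, and the four marked curves and $(Z,\Sigma+\Gamma)$ have stable models over $T$. The log dualizing sheaf of a stable family is nef on its total space \cite{Keel}. Let $W$ be a smooth projective $G$-equivariant model of $Z$ mapping to all these stable models. Pulling back log dualizing sheaves, we get nef divisors
\[
\omega_{\PP},\quad \omega_Y,\quad \omega_1,\dots,\omega_d,\quad \omega_Z
\]
on $W$, where $\omega_i$ is pulled back by $x_i$ from the stable model $\Xc$ of $X$. Set
\[
N_0:=\omega_Y+A,\qquad N_i:=\omega_i+A,\qquad Q:=\omega_Z+A.
\]
These divisors are nef and big.

\begin{theorem}\label{thm:curves}
There is a constant $C=C(m,d)$ such that $Q\preceq C N_1$. In particular $N_j\preceq CN_1$ for all $j$.
\end{theorem}

For $i\ne j$, adding $x_i$ and $x_j$ to the marked points of $X$ gives a rational map from $W$ to a moduli space of stable pointed curves. We may assume that it is a morphism. Let $D_{ij}$ be the pullback of the boundary divisor on which these two points lie alone on a rational tail. It is effective, and $x_i=x_j$ as maps to $\Xc$ on its support. By Knudsen's comparison formula \cite{Knu}, $\omega_i+D_{ij}$ is the cotangent line class at $x_i$, which is nef. Thus
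\begin{equation}\label{eq:D}
N_i+D_{ij}\ \text{ is nef,}\qquad (N_i-N_j)\cdot D_{ij}\equiv0 .
\end{equation}

Differentials give rational maps from $\omega_\PP$ to $\omega_Y$, $\omega_i$, $\omega_Z$. Call their divisors $\rho_Y,\rho_i,\rho_Z$. The coefficients of these divisors can be read off from nonarchimedean discs. Fix a prime divisor on $W$. Let $\KK$ be a complete algebraically closed extension of $\CC(W)$ for its valuation $v$. The generic point of $W$ defines unmarked $\KK$-points $z$, $x_i$, $y$ of $Z$, $X$, $Y$, and one of $\PP^1$. We use the following standard facts (see \cite[Ch.~4]{Ber} and \cite{BPR}).
\begin{enumerate}
\item An unmarked $\KK$-point $c$ of a stable marked curve lies in a \textbf{maximal disc} $\DD_c$, its connected component in the complement of the skeleton. An analytic map from an open disc which avoids the marked points and passes through $c$ lands in $\DD_c$.
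\item If $\zeta$ identifies $\DD_c$ with the open unit disc, then $d\zeta$ generates the log dualizing sheaf of the stable model at $c$. The coefficient of $D_{ij}$ is $v(\zeta(x_i)-\zeta(x_j))$ if $\DD_{x_i}=\DD_{x_j}$, and is zero otherwise.
\item A self-map $h$ of the open unit disc with $h(0)=0$ and $|h'(0)|=a>0$ has $a\le1$, and it maps $\{|\zeta|<a\}$ isomorphically onto $\{|\zeta|<a^2\}$.
\end{enumerate}
For example, the coefficient of $\rho_i-\rho_Y$ is the valuation of the derivative of $\DD_{x_i}\to\DD_y$ at $x_i$.

\begin{lemma}\label{lem:discs}
We have $0\le\rho_Y\le\rho_i\le\rho_Z$, $\ D_{ij}\le\rho_i-\rho_Y$, and $\rho_Z-\rho_Y\le2\sum_i(\rho_i-\rho_Y)$. Consequently
\begin{equation}\label{eq:order}
N_0\preceq N_i\preceq Q\preceq 2(N_1+\dots+N_d),\qquad D_{ij}\preceq N_i .
\end{equation}
\end{lemma}

\begin{proof}
Covers send maximal discs into maximal discs, which gives the first inequalities. Let $a_i$ be the absolute value of the derivative of $\DD_{x_i}\to\DD_y$ at $x_i$. As $x_i\neq x_j$ have the same image, (3) shows that $x_j$ is not within distance less than $a_i$ of $x_i$. This bounds $D_{ij}$.

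By (3), the subdisc of $\DD_y$ of radius $r=\min a_i^2$ about $y$ lifts to $X$ through each $x_i$. It therefore lifts to $Z$ through $z$, and the lift lands in $\DD_z$. So the derivative of $\DD_z\to\DD_y$ has absolute value at least $r$. This gives the last inequality.
\end{proof}

The next lemma says that if $Q$ has much larger volume than $N_0$, then the divisors $D_{ij}$ are large.

\begin{lemma}\label{lem:volume}
With $e=|G|$, we have $Q^m-N_0^m\le m e^m\sum_{i\ne j}Q^{m-1}\cdot D_{ij}$.
\end{lemma}

\begin{proof}
Let $\Zc$ be the stable model of $(Z,\Sigma+\Gamma)$. The points of $\Gamma$ give disjoint sections $\Gamma_b$, with stabilizers of order $e_b\ge2$. The quotient $\pi\cl\Zc\to\Yc=\Zc/G$ is an admissible cover of the stable model of $(Y,\Sigma+\pi(\Gamma))$ \cite{HM}. Summing over the image sections $\overline\Gamma_b$ in the last term,
\[
\omega_{\Zc/T}(\Sigma)=\pi^*\omega_{\Yc/T}(\Sigma)+\sum(e_b-1)\Gamma_b
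=\pi^*\Bigl(\omega_{\Yc/T}(\Sigma)+\sum(1-1/e_b)\overline\Gamma_b\Bigr).
\]
A fiber component on which $\omega_{\Yc/T}(\Sigma)$ is negative has degree $-1$ and meets at least two of the $\overline\Gamma_b$. So $\omega_{\Zc/T}(\Sigma)$ is relatively nef, and hence is pulled back from the stable model of $(Z,\Sigma)$. Thus $Q=\omega_{\Zc/T}(\Sigma)+A$. The divisor $Q-\sum(e_b-1)\Gamma_b$ has volume $N_0^m$, because forgetting marked points does not change the direct images of the powers of $\omega_{\Yc/T}(\Sigma)$.

Let $\psi_b=-\Gamma_b|_{\Gamma_b}$. This is nef, and $Q|_{\Gamma_b}=A+\psi_b$. Removing one copy of $\Gamma_b$ at a time gives
\[
h^0(kQ)-h^0\Bigl(kQ-k\sum(e_b-1)\Gamma_b\Bigr)\le\sum_b\sum_{0\le l<k(e_b-1)}h^0\bigl(T,kA+(k+l)\psi_b\bigr).
\]
By Riemann--Roch and Fujita vanishing, each term on the right is at most
\[
(ke)^{m-1}(A+\psi_b)^{m-1}/(m-1)!+O(k^{m-2}).
\]
Hence $Q^m-N_0^m\le me^m\sum_bQ^{m-1}\cdot\Gamma_b$. Finally, the stabilizer of $\Gamma_b$ sends some $i$ to some $j\ne i$. Then the strict transform of $\Gamma_b$ is a component of $D_{ij}$.
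\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:curves}]
It suffices to show that $N_1^m\ge c\,Q^m$ for some $c=c(m,d)>0$. Indeed $N_1^{m-1}Q\le Q^m$, so Siu's inequality \cite[Thm.~2.2.15]{Laz} then shows that $N_1-(c/2m)Q$ is big.

Suppose instead that there is a sequence of examples with $N_1^m/Q^m\to0$. We may assume that $G\subset\mathfrak S_d$ is constant. Divide all intersection numbers by $Q^m$. The divisors $Q$, $N_i$, $N_i+D_{ij}$ are nef and $\preceq2Q$, so their intersection numbers are bounded. Along a subsequence they converge to a $G$-invariant symmetric $m$-linear form in the symbols $Q,N_i,D_{ij}$. We compute with this form for the rest of the proof. It satisfies $Q^m=1$ and $N_1^m=0$, as well as the numerical consequences of \eqref{eq:D} and \eqref{eq:order}.

By Lemma~\ref{lem:volume} and symmetry, there is a $j$ such that $D:=D_{1j}$ has $D\,Q^{m-1}>0$. Let $k$ be maximal with $D\,N_1^kQ^{m-1-k}>0$. As $D\preceq N_1$,
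\begin{equation}\label{eq:pos}
N_1^{k+1}Q^{m-1-k}>0,
\end{equation}
and in particular $k\le m-2$. Consider the bilinear form $(u,u')=u\,u'N_1^kQ^{m-2-k}$. By the Hodge index theorem it has at most one positive eigenvalue. Maximality of $k$ and \eqref{eq:D} give
\[
(D,N_1)=(D,N_j)=0,\qquad (D,D)=(D,N_1+D)\ge0,\qquad (D,Q)>0.
\]
The form is negative semidefinite on $D^\perp$. For if $u\in D^\perp$ had positive square, then the form would be negative semidefinite on $u^\perp$, so $D$ would lie in its radical, contrary to $(D,Q)>0$. Therefore
\begin{equation}\label{eq:zero}
N_1^k(N_1+N_j)^2Q^{m-2-k}=0 .
\end{equation}

Now we use primitivity. The polynomial $(t_0Q+\sum t_iN_i)^m$ is a limit of volume polynomials of nef divisors. By Br\"and\'en and Huh \cite[Thms.~2.25 and 4.6]{BH} it is Lorentzian, so its exponents are the bases of an integral polymatroid. For $I\subset\{1,\dots,d\}$, the rank $r(I)$ is the degree of the polynomial in the variables $t_i$, $i\in I$. The function $r$ is submodular and $G$-invariant.

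By \eqref{eq:pos} we have $r(\{1\})\ge k+1$. If $r(\{1,j\})>k+1$, then by the augmentation property $t_1^{k+2}$ or $t_1^{k+1}t_j$ divides a monomial of the polynomial. As $N_i\preceq Q$, this contradicts \eqref{eq:zero}. So $r(\{1\})=r(\{1,j\})=k+1$.

By submodularity, the condition $r(\{i,i'\})=k+1$ is an equivalence relation on $\{1,\dots,d\}$, and each class has rank $k+1$. The relation is $G$-invariant and identifies $1$ with $j$. Since $G$ is primitive, there is only one class. Thus $r(\{1,\dots,d\})=k+1<m$, that is, $(\sum N_i)^m=0$. This contradicts $Q\preceq2\sum N_i$.
\end{proof}

\section{Adjoint Divisors on Galois Closures}\label{sec:adjoint}

In this section we prove Theorem~\ref{B}, whose notation we keep. The plan is to apply Theorem~\ref{thm:curves} to the lines in $\PP^m$ with a very general direction, and to compare $\rho_j$ with the ramification divisor
\[
R\sim K_X+(m+1)H
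\]
of $X\to\PP^m$.

Choose $k$ so that $kB$ is base point free and $kR\sim kB+E$ with $E$ effective. The linear system $|kB|+E\subset|kR|$ is spanned by rational functions $s_1,\dots,s_n$ with poles bounded by $kR$. Choose affine coordinates $y_1,\dots,y_m$ on $\PP^m$ so that no component of the ramification divisor of $Z\to\PP^m$ maps into $\{y_1=0\}$, $\{y_1=1\}$, or the hyperplane at infinity. Let $k_0\subset\CC$ be a countable algebraically closed field over which all of this is defined. Choose $p=(p_1,\dots,p_m)\in\CC^m$ with coordinates algebraically independent over $k_0$.

Let $\PP^m\dra T=\PP^{m-1}$ be the projection along $p$, and let $A=\Oc_T(1)$. The function $y_1$ identifies the generic fiber with $\PP^1$. This fiber is a generic line over $k_0$. By Bertini's theorem its preimages in $Y$, $X$, $Z$ are smooth and geometrically irreducible. Moreover $R$ restricts to the ramification divisor of the preimage in $X$ over the line. So we are in the situation of \S\ref{sec:curves}, and we get a generically finite map $W\to Z$, which we may take to be a morphism. For a divisor $D$ on $W$, let $\overline D$ be its pushforward to $Z$ divided by $\deg(W/Z)$. This operation preserves the order $\preceq$.

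\begin{lemma}\label{lem:lines}
For each $j$ we have:
\begin{enumerate}
\item $\overline\rho_j\le2x_j^*R$;
\item the poles of $x_j^*s_1,\dots,x_j^*s_n$ are bounded by $2mk\,\overline\rho_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w$ be a prime divisor on $Z$ with local equation $u$. Choose a divisor of $W$ over $w$, take $\KK$ as in \S\ref{sec:curves}, and normalize the valuation by $v(u)=1$. Let $y\in\PP^m(\KK)$ be the image of the generic point of $Z$. Let $\DD$ be the maximal disc at $y$ on the marked line $\{y+\zeta p\}$. The derivative of $\DD_{x_j}\to\DD$ at $x_j$ has absolute value $|u|^\rho$ for some $\rho\ge0$. The coefficient of $w$ in $\overline\rho_j$ is an average of such numbers $\rho$, so it suffices to bound $\rho$.

(1) If $w$ does not map to infinity, then $\DD\subset\{|\zeta|<1\}$. If it does, then it dominates the hyperplane at infinity, so $|y_1|=\max|y_l|$ and $\DD=\{|\zeta|<|y_1|\}$. In either case $\DD$ lies in the residue polydisc of $y$ in $\PP^m$. On residue polydiscs, the map $X\to\PP^m$ is given by integral power series. Its Jacobian at $x_j$ has absolute value $J=|u|^{\ord_w x_j^*R}$. By the nonarchimedean inverse function theorem, it has an inverse through $x_j$ on the open polydisc of radius $J^2$ about $y$. So the subdisc of $\DD$ of relative radius $J^2$ lifts into $\DD_{x_j}$. Hence $|u|^\rho\ge J^2$.

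(2) We may assume that $w$ is a component of $x_j^*R$. Then $w$ is defined over $k_0$, and $\DD=\{|\zeta|<1\}$. By fact (3) of \S\ref{sec:curves}, the disc $\{|\zeta|<|u|^{2\rho}\}$ lifts to an analytic section $\gamma$ through $x_j$. A section avoids the ramification points, so $s\circ\gamma$ has no poles for $s=s_1,\dots,s_n$. Fix a rational number $\tau>2\rho$. Let $v_\tau$ be the Gauss valuation of radius $|u|^\tau$ on functions of $\zeta$. The maximum principle gives
\[
\ord_w(x_j^*s)\ge v_\tau(s\circ\gamma).
\]

Using $\gamma$ and the generic point $z$ of $Z$, regard $v_\tau$ as a valuation on $k_0(X\times Z)$. We compute its restriction to $k_0(\PP^m\times Z)=k_0(Z)(y_1',\dots,y_m')$. Here $y_l'-y_l=\zeta p_l$, and the $p_l$ are algebraically independent over the residue field $k_0(w)$. So the restriction is the monomial valuation with weight $1$ on $u$ and weight $\tau$ on each $y_l'-y_l$. Its log discrepancy for the pair $(\PP^m\times Z,\PP^m\times w)$ is $m\tau$. By the ramification formula, the log discrepancy of $v_\tau$ for $(X\times Z,X\times w)$ is $m\tau-v_\tau(R)$. This pair is log canonical over the generic point of $w$. Therefore $v_\tau(R)\le m\tau$, and so $v_\tau(s\circ\gamma)\ge-km\tau$. Let $\tau$ decrease to $2\rho$.
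\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
As $kB$ is base point free, the least divisor bounding the poles of all the $x_j^*s_l$ is $x_j^*(kR-E)\sim kx_j^*B$. So Lemma~\ref{lem:lines}(2) gives $x_j^*B\preceq2m\overline\rho_j$. We have $N_j\sim\rho_j+\omega_\PP+A$. Both $\omega_\PP$ and $A$ are moving parts of subsystems of $|H|$. By Theorem~\ref{thm:curves} and Lemma~\ref{lem:lines}(1),
\[
\overline\rho_j\preceq\overline N_j\preceq C\,\overline N_1\preceq C\,(2x_1^*R+2H).\qedhere
\]
\end{proof}

\section{Rationally Connected Fibrations over K3 Surfaces}\label{sec:fib}

In this section we prove Theorem~\ref{C}. We treat Fano fibrations first, and reach the general case by the minimal model program. None of the constants depend on $S$.

\begin{definition}
Let $b$ be a rational number. A vector bundle $E$ on $S$ is \textbf{$b$-positive} if $\Sym^jE\otimes L^{jb}$ is generically generated by global sections for all sufficiently divisible $j$.
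\end{definition}

We need weak positivity in the following form.

\begin{lemma}\label{lem:wp}
Let $g\cl X\to T$ be a fibration with $T$ smooth, and let $(X,\Delta)$ be a pair which is klt over the generic point of $T$.
\begin{enumerate}
\item If $K_{X/T}+\Delta\sim_\QQ g^*D$, then $D$ is pseudoeffective.
\item Suppose that $T=S$, that $N$ is an integral divisor with $N+bL\sim_\QQ K_X+\Delta$ for some $b\ge0$, and that $E=g_*\Oc_X(N)$ is locally free. Then $E$ is $b'$-positive for all $b'>b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from \cite[Thm.~4.13]{Cam}. Part (2) is Viehweg's fiber product argument \cite{Vie} (see \cite[\S3]{Hor}). Passing to a log resolution and rounding, we may assume that $X$ is smooth and $(X,\Delta)$ is klt. This replaces $E$ by a subsheaf of the same rank. Apply the Koll\'ar--Nadel vanishing theorem on a resolution of the main component of the $j$-fold fiber product. By Mumford regularity, $E^{\otimes j}\otimes L^{\lceil jb\rceil+3}$ is generically generated for every $j$.
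\end{proof}

We also use two theorems of Birkar.
\begin{itemize}
\item[(B1)] \cite[Thms.~1.1 and 1.8]{Bir1}. Given $m$ and $\delta$, there are integers $k,l,r$ and a rational number $\eta\in(0,1)$ as follows. Let $(F,\Delta)$ be a projective $\delta$-lc pair of dimension at most $m$, with $-K_F$ ample and $\Delta\sim_\QQ-K_F$. Then $-kK_F$ is very ample and Cartier, the image of $F$ is cut out by forms of degree $l$, and $h^0(-klK_F)\le r$. Moreover $(F,\Delta+\eta D)$ is klt for every effective $D\sim_\QQ-K_F$.
\item[(B2)] \cite[Thm.~1.1]{Bir2}. Given $m$ and $\delta$, there is a $\delta'>0$ as follows. Let $g\cl X\to V$ be a fibration with $\dim X\le m$ and $-K_X$ big over $V$. Let $(X,\Delta)$ be $\delta$-lc with $K_X+\Delta\sim_\QQ g^*A$. Then the generalized pair on $V$ given by the canonical bundle formula is $2\delta'$-lc. In particular, for every ample $\QQ$-divisor $A'$ there is a $\delta'$-lc pair $(V,\Delta_V)$ with $K_V+\Delta_V\sim_\QQ A+A'$.
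\end{itemize}

\begin{proposition}\label{prop:fano}
Given $m$ and $\delta$, there is an $\eps>0$ with the following property. Let $g\cl X\to S$ be a fibration with $\dim X\le m$ and $-K_X$ ample over $S$, which maps no divisor to a point. Suppose that $(X,\Delta)$ is $\delta$-lc and $K_X+\Delta\sim_\QQ aL$ with $a\le\eps/\lambda$. Then $X\cong S\times F$ over $S$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:wp}(1) we have $a\ge0$. Take $k,l,r,\eta$ from (B1). For $n\in\{k,kl\}$ put $E_n=g_*\Oc_X(-nK_X)$. This sheaf is reflexive because no divisor maps to a point. So it is a vector bundle, of rank at most $r$.

First we bound $E_n$ from below, by a bootstrapping argument of Viehweg and Popa--Schnell \cite{Vie,PS}. Let $\beta$ be the infimum of the rational numbers $b\ge0$ such that a multiple of $-K_X+bL$ has no base points on the generic fiber. For $b>\beta$, choose a general $D\sim_\QQ-K_X+bL$ with small coefficients. By (B1), the boundary $(1+\eta)\Delta+(n-\eta)D$ is klt on the generic fiber. Also
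\[
K_X+(1+\eta)\Delta+(n-\eta)D\sim_\QQ-nK_X+\bigl((1+\eta)a+(n-\eta)b\bigr)L.
\]
By Lemma~\ref{lem:wp}(2), $E_n$ is $b'$-positive for all $b'>2a+(n-\eta)\beta$. Taking $n=k$ gives $k\beta\le2a+(k-\eta)\beta$, so $\beta\le2a/\eta$. Thus both bundles are $b'$-positive for some $b'\le C\eps/\lambda$, where $C=C(m,\delta)$.

Next we bound $E_n$ from above. Let $\Gamma\in|L|$ be general and let $X_\Gamma=g^{-1}(\Gamma)$. Suppose that $E_n|_\Gamma$ has a semistable subbundle of slope greater than $nc$, with $c>0$ rational. High symmetric powers of this subbundle produce an effective divisor
\[
D\sim_\QQ-K_{X_\Gamma/\Gamma}-c\cdot(\text{fiber}).
\]
The boundary $(1-\eta)\Delta|_{X_\Gamma}+\eta D$ is klt on the generic fiber. So Lemma~\ref{lem:wp}(1) gives $(1-\eta)aL^2-\eta c\ge0$.

Write $c_1(E_n)=c_nL$. The two bounds give $-rb'\le c_n\le rna/\eta$. For small $\eps$, the integer $c_n$ is therefore zero, and $E_n$ is trivial by Proposition~\ref{prop:bundle}. The multiplication map $\Sym^lE_k\to E_{kl}$ is then constant. Its kernel defines a subvariety $S\times F\subset\PP(E_k)$, and $X\dra S\times F$ is an isomorphism on generic fibers. In particular $F$ is a klt Fano variety, embedded by $-kK_F$.

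It remains to compare the two models in codimension one. Let $s\in H^0(X,-kK_X)$ be general. As a rational section of $-kK_{S\times F}$, it has divisor $S\times F_s+\operatorname{div}(h)$, where $F_s$ is a general hyperplane section and $h\in\CC(S)^*$. Let $D$ be a prime divisor on $X$ over a curve $\Gamma'\subset S$. Let $\mu\ge1$ be its multiplicity in $g^*\Gamma'$, and let $\alpha$ be its log discrepancy over $S\times F$. Then
\[
0\le\ord_D(s)=\mu\ord_{\Gamma'}(h)-k(\alpha-1).
\]
If $D=\Gamma'\times F$, then $\alpha=1$. Otherwise $\alpha>\mu\ge1$, because $(S\times F,\Gamma'\times F)$ is plt over the generic point of $\Gamma'$. So $h$ has no poles. It is therefore constant, and the second case never occurs. Thus $X\dra S\times F$ is an isomorphism in codimension one. As $-K$ is ample over $S$ on both sides, it is an isomorphism.
\end{proof}

\begin{definition}
A $\QQ$-divisor $D$ on a variety over $S$ is \textbf{$\eps$-thin} if $D-(\eps/\lambda)L$ is not pseudoeffective.
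\end{definition}

Thinness is an open condition on the class of $D$, and it is preserved when $\eps$ increases.

\begin{proposition}\label{prop:product}
Given $m$ and $\delta$, there is an $\eps>0$ with the following property. Let $X\to S$ be a fibration with rationally connected general fibers and $\dim X\le m$. Suppose that $(X,\Delta)$ is $\delta$-lc, and that $K_X+\Delta$ is $\eps$-thin and ample over $S$. Then $X\cong S\times V$ over $S$.
\end{proposition}

\begin{remark}\label{rem:slice}
As $H^1(S,\Oc_S)=0$, we can then write $K_X+\Delta\sim_\QQ aL+A_V$ with $A_V$ ample on $V$. Thinness gives $a<\eps/\lambda$.
\end{remark}

\begin{proof}[Proof of Proposition~\ref{prop:product}]
We use induction on $m$. Choose a log resolution $X'\to X$ on which the effective part of the crepant boundary has smooth support \cite[Prop.~2.36]{KM}. Add to this effective part a small multiple of a general $\QQ$-divisor in the class $K_X+\Delta+nL$, which is ample on $X$ for $n\gg0$. After halving $\delta$, we obtain a pair $(X',\Delta')$ such that:
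\begin{itemize}
\item $\Delta'$ is big and has multiplicity at most $1-\delta$ at every point;
\item $K_{X'}+\Delta'$ is $\eps$-thin, and its canonical model over $S$ is $X$.
\end{itemize}
Recall that a boundary of multiplicity at most one on a smooth variety is canonical. Let $t\in[0,1)$ be the least number such that $K_{X'}+t\Delta'$ is pseudoeffective over $S$. We claim that for small $\eps$:
\begin{quote}
There is a birational map $X'\dra S\times F$ over $S$, with $F$ smooth and projective, such that the birational transform $\overline\Delta$ of $\Delta'$ satisfies $\overline\Delta\sim_\QQ aL+\Delta_F$ with $ta<\eps/\lambda$.
\end{quote}
Here $\Delta_F$ is a $\QQ$-divisor class on $F$.

If $\dim X=2$, then $t=0$ and we take $F$ to be a point. Otherwise $t>0$, as the general fibers are rationally connected. By \cite{BCHM}, $t$ is rational and $(X',t\Delta')$ has a good minimal model over $S$. Run a $K$-MMP over its ample model. We obtain a birational contraction $X'\dra X_1$ and a Mori fiber space $g\cl X_1\to V_1$ over $S$. If $\Delta_1$ is the transform of $\Delta'$, then $(X_1,t\Delta_1)$ is $\delta$-lc and
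\[
K_{X_1}+t\Delta_1\sim_\QQ g^*A,
\]
with $A$ nef over $S$. On a common resolution, $K_{X'}+t\Delta'-g^*A$ is $\QQ$-linearly equivalent to an effective divisor. So $A$ is $\eps$-thin.

Apply (B2) with $A'$ so small that $A+A'$ is still $\eps$-thin. By induction and Remark~\ref{rem:slice}, we have $V_1\cong S\times V_2$, and $A$ restricts to $a_1L$ on the slices $S\times\{\mathrm{pt}\}$, with $a_1<\eps/\lambda$.

A Mori fiber space maps no divisor to a subset of codimension two or more. So Proposition~\ref{prop:fano} applies over the geometric generic point of $V_2$, whose residue field we may identify with $\CC$. It shows that the sheaves $g_*\Oc(-nK_{X_1})$ are trivial on the geometric generic slice, and hence on the generic slice. Taking the relative Proj, we see that an open subset of $X_1$ is isomorphic to $S\times F^\circ$ with $F^\circ$ smooth. On the slices of this product, $K_{X_1}$ is trivial and so $t\Delta_1\sim_\QQ a_1L$. A smooth compactification $F$ of $F^\circ$ satisfies the claim, with $ta=a_1$.

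Blowing up $F$ does not change $a$. So we may assume two further properties. First, the components of $\Delta'$ which appear as divisors $S\times E$ on some blowup of $F$ already appear on $S\times F$, and they are smooth and disjoint there. Second, no other component of $\overline\Delta$ contains a slice $S\times\{\mathrm{pt}\}$. For the second property, resolve the rational maps from $F$ to linear systems on $S$ which these components define. Restricting to slices and using \eqref{mult}, we find that $\overline\Delta$ has multiplicity at most $1-\delta+2a\lambda$ everywhere.

Assume $\eps\le\delta/2$, and set $s=\min\{1,\delta/(2a\lambda)\}$. Then $s\ge t$ by the claim, and $(S\times F,s\overline\Delta)$ is canonical. Let $X''$ be a common resolution of $X'$ and $S\times F$, and let $\Delta''$ be the birational transform of $\Delta'$. Then $K_{X''}+s\Delta''$ is the pullback of $K_{X'}+s\Delta'$ plus an effective divisor exceptional over $X'$. It is also the pullback of
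\[
K_{S\times F}+s\overline\Delta\sim_\QQ saL+(K_F+s\Delta_F)
\]
plus an effective divisor exceptional over $S\times F$. As $s\ge t$, the class $K_F+s\Delta_F$ is pseudoeffective. Hence $saL\preceq K_{X'}+\Delta'$. Thinness gives $sa<\eps/\lambda\le\delta/(2\lambda)$, which forces $s=1$. So $(X',\Delta')$ and $(S\times F,\overline\Delta)$ have the same canonical model over $S$. For the first pair this model is $X$, and for the second it is a product.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Let $\Delta\sim_\QQ(m+2)H$ be general with small coefficients. The divisor $K_X+(m+1)H$ is linearly equivalent to the ramification divisor of a generically finite map to $\PP^m$. So $K_X+\Delta$ is big. By \cite{BCHM}, the pair has a canonical model $(X^c,\Delta^c)$ over $S$, and this model is $\frac12$-lc.

Take $\eps<1$ as in Proposition~\ref{prop:product} for $\delta=\frac12$. If $K_X+\Delta$ is $\eps$-thin, then so is $K_{X^c}+\Delta^c$. Then $X^c\cong S\times V$, and by Remark~\ref{rem:slice}, $\Delta^c$ restricts to $aL$ on a general slice, with $a<1$. But the pushforward of $H$ to $X^c$ is a big integral divisor. It restricts to a positive integer multiple of $L$ on a general slice. So $a\ge m+2$, a contradiction.
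\end{proof}

\section{The Stable Degree of Irrationality}\label{sec:proof}

In this section we prove Theorem~\ref{A}. Its first statement is the special case $X=S\times\PP^k$, $Y=\PP^{k+2}$ of the second. So let $f\cl X\to S$ have rationally connected general fibers, and let $\phi\cl X\dra Y$ have degree at most $d$, with $H^{2,0}(Y)=0$. We must bound $\lambda$ in terms of $d$. All function fields will be represented by smooth projective models.

We begin by passing to the step of the cover at which the $2$-form stops descending, and by bounding the dimension.

\begin{lemma}\label{lem:reduce}
We may assume that $\phi$ is primitive, of degree $e\le d$, and that the map $Y\dra\Sym^eS$ given by the fibers of $\phi$ is generically finite onto its image. In particular $m:=\dim X\le2d$.
\end{lemma}

\begin{proof}
Among the fields between $\CC(Y)$ and $\CC(X)$ whose models have a nonzero holomorphic $2$-form, choose a minimal one $\CC(X_1)$. Let $\CC(Y_1)$ be a maximal proper subfield of it containing $\CC(Y)$. Then $X_1\dra Y_1$ is primitive and $H^{2,0}(Y_1)=0$.

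Let $S_1$ be the base of the maximal rationally connected fibration of $X_1$. It is dominated by $S$ and carries a holomorphic $2$-form. So its minimal model, which we again call $S_1$, is a K3 surface. As $\CC(S_1)$ is algebraically closed in $\CC(X_1)$, the map $S\dra S_1$ has degree $e_1\le d$. Pullback embeds the transcendental lattice of $S_1$ with finite index in that of $S$, multiplying the form by $e_1$. Both lattices therefore have rank $21$. Thus $\Pic(S_1)=\ZZ L_1$, and comparing discriminants gives $e_1^{21}L_1^2\ge L^2$. So we may replace $(S,X,Y)$ by $(S_1,X_1,Y_1)$.

Let $Z$ be the Galois closure of $\phi$, with group $G$. Let $G_1\subset G$ be the subgroup fixing $\CC(X)$. Let $\CC(Z')\subset\CC(Z)$ be generated by the conjugates of $\CC(S)$. The kernel of the action of $G$ on $Z'$ is normal, so by primitivity it is trivial or transitive. If it were transitive, then $\CC(S)\subset\CC(Y)$, contrary to $H^{2,0}(Y)=0$. So $Z'/G_1\dra Z'/G$ is primitive of the same degree as $\phi$. The general fibers of $Z'/G_1\dra S$ are dominated by those of $f$, so they are rationally connected. Also $Z'/G$ is dominated by $Y$, so it has no holomorphic $2$-form. Since $Z'$ is birational to a subvariety of $S^e$, this cover has the required properties.
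\end{proof}

Choose models on which $f$, $\phi$ and $Y\to\Sym^eS$ are morphisms, and put
\[
M:=\phi_*f^*L.
\]
This is the pullback of the ample class on $\Sym^eS$ induced by $L$. So it is nef and big, and its pullback to $Z$ is $\sum_jx_j^*f^*L$.

\begin{lemma}\label{lem:div}
There is an integral divisor $M_0$ on $Y$ with $M\equiv\lambda^2M_0$.
\end{lemma}

\begin{proof}
The morphism of Hodge structures $\phi_*f^*\cl H^2(S,\QQ)\to H^2(Y,\QQ)$ kills $H^{2,0}(S)$. So it kills the transcendental part $L^\perp$, which is irreducible. The lattice $H^2(S,\ZZ)$ is unimodular and $L$ is primitive, so there is an integral class $x$ with $x\cdot L=1$. Then $L-\lambda^2x\in L^\perp$. Hence $M=\lambda^2\phi_*f^*x$ in rational cohomology, and $\phi_*f^*x$ is an integral class of type $(1,1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
As $M_0$ is nef and big, $|K_Y+cM_0|$ defines a birational map for some $c=c(m)$ \cite[Thm.~5.9]{Kol}. After blowing up $Y$ and $X$, its moving part $H_0$ is big and base point free. Since $\phi^*K_Y\preceq K_X$, on $X$ we have
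\begin{equation}\label{eq:H}
H_0\preceq K_X+\frac{c}{\lambda^2}M .
\end{equation}
Put $H=2H_0$. General sections of $H$ define a generically finite morphism $Y\to\PP^m$.

Apply Theorem~\ref{C} to $H_0$, with $\eps$ rational. Choose a rational number $b$ with $\eps/(2\lambda)\le b\le\eps/\lambda$, and let $B=bf^*L$. Then $B$ is semiample and $K_X+(m+1)H-B$ is big. So Theorem~\ref{B} applies. Summing its conclusion over $j$ and pushing forward by $x_1$ gives
\[
\frac1\lambda M\preceq C\bigl(K_X+(m+2)H\bigr),
\]
where $C$ depends only on $d$. Combining this with \eqref{eq:H}, we find positive constants $C_1,C_2$ depending only on $d$ such that
\[
\Bigl(\frac1\lambda-\frac{C_1}{\lambda^2}\Bigr)M\preceq C_2K_X .
\]
If $\lambda>C_1$, then $K_X$ is big. But $X$ is either uniruled or birational to a K3 surface. Therefore $\lambda\le C_1$.
\end{proof}

\begin{remark}
The constant in Theorem~\ref{thm:curves} comes from a compactness argument, so the proof does not give an explicit value of $g_0$.
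\end{remark}

\begin{problem}
Determine the rate of growth of $\sirr(S)$. Is it comparable to $\sqrt g$?
\end{problem}

\appendix

\section{}\label{app}

Here we prove the result on vector bundles used in Proposition~\ref{prop:fano}. It is a quantitative relative, for K3 surfaces, of the flatness criteria of H\"oring and Peternell \cite{HP}. The proof uses the differentiation method of Ein, Lazarsfeld, and Nakamaye \cite{ELN}. We use $\QQ$-twists as in \cite[\S6.2]{Laz}, allowing real coefficients, and $\PP(E)$ is the bundle of one-dimensional quotients.

\begin{lemma}\label{lem:tangent}
The twisted bundle $T_S\langle6L/\lambda\rangle$ is nef.
\end{lemma}

\begin{proof}
Let $2\delta$ be the class of the exceptional divisor of the Hilbert scheme $S^{[2]}$. By \cite{HT} or \cite[Thm.~12.2]{BM}, the Mori cone of $S^{[2]}$ is generated by its positive cone and by integral curve classes of Beauville--Bogomolov square at least $-5/2$. Write a generator as $kL-(n/2)\delta$. Its square is $k^2\lambda^2-n^2/2$, its $L$-degree is $k\lambda^2\ge0$, and its $\delta$-degree is $n$. If $k=0$, then it is contracted by the Hilbert--Chow morphism and $n\le0$. Otherwise the bound on the square gives $n\le3k\lambda$.

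So $L-(\lambda/3)\delta$ is nef. On the exceptional divisor $\PP(\Omega_S)$, the class $L$ restricts to $2L$ and $-\delta$ restricts to the tautological class. Finally $\Omega_S\cong T_S$.
\end{proof}

\begin{proposition}\label{prop:bundle}
For every $r$ there is an $\eps>0$ with the following property. If $E$ is a vector bundle of rank $r$ on $S$ with $c_1(E)=0$, and $E$ is $b$-positive for some $0\le b\le\eps/\lambda$, then $E$ is trivial.
\end{proposition}

\begin{proof}
We may assume $r\ge2$. Let $\xi$ be the tautological class on $P=\PP(E)$. Put $\nu=2(r\eps)^{1/r}$, and assume $r\nu\le1/2$. Take $j\ge r$ sufficiently divisible, and let $n$ be the rank of $\Sym^jE$. Choose $n$ generically independent sections of $\Sym^jE\otimes L^{jb}$. Their determinant is a nonzero section of $L^{njb}$. By \eqref{mult}, it has multiplicity at most $2nj\eps$ everywhere.

View these as sections of $j(\xi+bL)$ on $P$. Suppose that they all vanish to order at least $i$ at a point of $P$ over $p\in S$, where $i\le j$. Choose a local frame of $E$ in which this point is $[1:0:\dots:0]$. The coefficient of a monomial of degree $l<i$ in the last $r-1$ variables then vanishes to order at least $i-l$ at $p$. So the determinant vanishes at $p$ to order at least
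\[
\sum_{l<i}(i-l)\binom{l+r-2}{r-2}=\binom{i+r-1}{r}\ge\frac{i^r}{r!}.
\]
As $n\le(2j)^{r-1}/(r-1)!$, we get $i\le\nu j$. Thus at every point of $P$, some section of $j(\xi+bL)$ has multiplicity at most $\nu j$.

Let $\theta\ge0$ be least such that $\xi+\theta L$ is nef. Since $E^*\cong\bigwedge^{r-1}E$, the twist $E^*\langle(r-1)\theta L\rangle$ is nef. The relative Euler sequence and Lemma~\ref{lem:tangent} show that $T_P\langle(r\theta+6/\lambda)L\rangle$ is nef. Given a curve $\Gamma\subset P$, choose a section whose multiplicity $i$ along $\Gamma$ is at most $\nu j$. Its derivative of order $i$ is a nonzero map
\[
\Sym^iT_P|_\Gamma\to\Oc_\Gamma\bigl(j(\xi+bL)\bigr).
\]
Therefore $(\xi+bL)\cdot\Gamma\ge-\nu(r\theta+6/\lambda)L\cdot\Gamma$. It follows that $\theta\le b+\nu(r\theta+6/\lambda)$, and so $\theta\lambda\le2\eps+12\nu$.

Now take $\eps$ small. As $\xi+\theta L$ is nef,
\[
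0\le(\xi+\theta L)^{r+1}=-c_2(E)+\binom{r+1}{2}\theta^2\lambda^2,
\]
which forces $c_2(E)\le0$. A torsion-free quotient of $E$ has first Chern class $cL$ with $c\ge-r\theta>-1$. So $c\ge0$, and both $E$ and $E^*$ are slope semistable of degree zero. For such a bundle the evaluation map on global sections is injective. By Riemann--Roch and Serre duality,
\[
h^0(E)+h^0(E^*)\ge2r-c_2(E)\ge2r .
\]
Hence $h^0(E)=r$, and the evaluation map $\Oc_S^{\oplus r}\to E$ is an isomorphism.
\end{proof}

\end{document}
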